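\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\hh}[1]{\langle #1\rangle}
\newcommand{\tS}{\widetilde S}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}

\title[Isolated parabolic complex tangents]{Formal rigidity of real analytic
surfaces near isolated parabolic complex tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the holomorphic equivalence of real analytic surfaces in $\C^2$ at a
parabolic complex tangent. The surfaces with a curve of such complex tangents,
among them the real Lagrangian surfaces of Webster and Gong, are known to form
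one formal class with infinitely many holomorphic classes. We show that every
other parabolic formal class contains at most two holomorphic classes, and that
this bound is attained. The reason is that for a parabolic pair of involutions
with an isolated fixed point, the formal invariants determine the Stokes maps up
to a translation.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a real analytic surface in $\C^2$ with a complex tangent at $0$. The
complex tangent is \emph{parabolic} in the sense of E.~Bishop \cite{B} if, in
suitable holomorphic coordinates,
\begin{equation}\label{M}
M\colon\ z_2=2z_1\overline z_1+\overline z_1^{\,2}+O(3).
\end{equation}
Then either the complex tangents of $M$ fill a curve, or $0$ is isolated among
them. The first case includes the real Lagrangian surfaces with a non-degenerate
complex tangent. S.~M.~Webster \cite{W} proved that these are formally equivalent
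to a quadric, and X.~Gong \cite{G} proved that the normalization diverges for a
dense set of them. Using the method of S.~M.~Voronin \cite{Vo}, P.~Ahern and Gong
\cite{AG} showed that all surfaces of the first kind form a single formal class,
whose holomorphic classes form a moduli space of infinite dimension. The purpose
of this paper is to show that the opposite happens at an isolated parabolic
complex tangent.

How far the formal class of a surface determines its holomorphic class has been
studied since the work of J.~K.~Moser and Webster \cite{MW}. At an elliptic
complex tangent it determines it completely \cite{MW,Mo,HY}. At a hyperbolic one
it does not in general \cite{MW,KS}; see the survey \cite{GS}. We know of no
earlier answer for isolated parabolic complex tangents, although they are the
generic parabolic ones.

To state the result, recall that Moser and Webster attach to \eqref{M} two
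holomorphic involutions $\tau_1,\tau_2$ of $(\C^2,0)$, with linear parts
conjugate to $(x,y)\mapsto(-x,y\mp2x)$. Each has a smooth curve of fixed points.
We call any such pair an \emph{isolated parabolic pair} if the two curves are
distinct. The map $\sigma=\tau_1\tau_2$ is unipotent, so it has formal iterates
$\sigma^c$, $c\in\C$, whose coefficients are polynomials in $c$. Let
$\overline M=\{\overline z: z\in M\}$ be the mirror image of $M$.

\begin{thm}\label{t1}
Let $M\subset\C^2$ be a real analytic surface with an isolated parabolic complex
tangent at $0$.
\begin{enumerate}
\item[(i)] The real analytic surfaces formally equivalent to $M$ form at most two
holomorphic equivalence classes.
\item[(ii)] $\overline M$ is formally equivalent to $M$. If $\sigma^{1/2}$
diverges, then every real analytic surface formally equivalent to $M$ is
holomorphically equivalent to $M$ or to $\overline M$.
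\item[(iii)] If $\sigma^c$ converges for all rational $c$, then every formal
equivalence of $M$ with a real analytic surface converges.
\end{enumerate}
There are such surfaces $M$ which are not holomorphically equivalent to
$\overline M$.
\end{thm}

Thus the class studied in \cite{W,G,AG} is the only parabolic formal class with
more than two holomorphic classes. In all others the holomorphic classification
reduces to the formal one, up to a twofold ambiguity. We do not claim that any
formal normal form converges. Theorem~\ref{t1} will follow from a statement in
which the real structure plays no role.

\begin{thm}\label{t2}
Let $(\tau_1,\tau_2)$ and $(\tau_1',\tau_2')$ be isolated parabolic pairs, and let
$\Phi$ be a formal transformation with $\Phi\tau_j=\tau_j'\Phi$ for $j=1,2$. Then
$\Phi\circ\sigma^c$ converges for some rational number $c$.
\end{thm}

In section 2 a weighted blow-up turns $\sigma$ into a perturbation of a small
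translation on a flat surface with one or two punctures. The formal invariants
are the periods of the formal linearization. In section 3 we sum this
linearization away from slits issuing from the punctures. Its jumps across the
slits are Stokes maps of \'Ecalle--Voronin type. In section 4 we show that when
two slits merge into a saddle connection, the periods jump by a commutator of
Stokes maps. There are so many saddle connections that these commutators
determine the Stokes maps up to a translation. This gives Theorem~\ref{t2} in
section 5, and Theorem~\ref{t1} in section 6.

Several ideas are borrowed. The jump of periods at a saddle connection is modelled
on the exact WKB method \cite{DDP}. Stokes phenomena at such a fixed point were
studied for the H\'enon map by V.~Gelfreich and D.~Sauzin \cite{GeS}.
Lemma~\ref{cyl} constructs invariant curves with a non-real rotation number, in
the spirit of \cite{CMS}. Lemma~\ref{watson} is a form of the relative Watson
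lemma \cite{MR}. The final example deduces divergence from the linearized
equation, as in \cite{G}, by the Ilyashenko--P\'erez-Marco argument \cite{PM}.

\section{Formal theory and a flat surface}

The involutions of $M$ act on its complexification $M^c\cong(\C^2,0)$. They are
the covering transformations of the two projections of $M^c$ to $\C^2$, and
$\tau_2=\rho\tau_1\rho$ for the anti-holomorphic involution $\rho$ fixing $M$.
Formal equivalences of $M$ with $M'$ correspond to formal maps $\Phi$ with
$\Phi\tau_j=\tau_j'\Phi$ and $\Phi\rho=\rho'\Phi$, and convergent ones correspond
to convergent ones \cite{MW}; see also \cite{AG,GS}. The complex tangents are the
points of $M$ on the fixed curves of the $\tau_j$. Since $\rho$ interchanges these
curves, the complex tangent is isolated exactly when the pair is.

Let $(\tau_1,\tau_2)$ be an isolated parabolic pair. Choose coordinates with
$\tau_1(x,y)=(x,-y)$, and write the relation $\xi'=\sigma(\xi)$ as
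\begin{equation}\label{mid}
\xi'-\xi=G\bigl((\xi+\xi')/2\bigr).
\end{equation}
The identity $\tau_1\sigma\tau_1=\sigma^{-1}$ means $G\tau_1=-\tau_1G$. So
$G=(yG_1(x,y^2),G_2(x,y^2))$ with $G_1(0)\ne0$. The fixed curve of $\tau_2$ is
$2y=-G_2(x,0)$, so $G_2(x,0)$ has a finite order $n\ge2$. Give $x,y$ the weights
$2,n+1$. After a scaling, the terms of lowest weight in the components of
$\sigma-\id$ are
\begin{equation}\label{lead}
\bigl(2y,\ (n+1)x^n\bigr).
\end{equation}

Let $\Phi$ be as in Theorem~\ref{t2}, with $\tau_1'=\tau_1$ in suitable
coordinates. Then $\Phi=(f(x,y^2),y\,g(x,y^2))$. Conjugating the second pair by
the diagonal linear part of $\Phi$, we may assume that $\Phi$ is the identity up
to terms of higher weight. Then $\sigma'$ also has the leading terms \eqref{lead}.
Objects attached to $\sigma'$ will carry a prime.

\subsection*{The blow-up}
Put $\kappa=n-1$ and
\[
S=\{Y^2=X^{n+1}+1\}\subset\C^2,\quad ds=\frac{dX}{2Y},\quad
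(x,y)=(\delta^2X,\delta^{n+1}Y),\quad \epsilon=\delta^\kappa .
\]
The form $ds$ makes $S$ a flat surface. Its completion adds one or two points,
the \emph{holes}. The involution $\tau_1$ lifts to $\iota(X,Y)=(X,-Y)$, whose
fixed points are the \emph{Weierstrass points}. The vector field \eqref{lead}
preserves $y^2-x^{n+1}=\delta^{2n+2}$ and lifts to $\epsilon\,\partial_s$. Hence
$\sigma$ lifts to
\begin{equation}\label{lift}
\sigma(s,\delta)=\bigl(s+\epsilon(1+O(\delta)),\ \delta(1+O(\epsilon\delta))\bigr).
\end{equation}
At distance $d<1$ from the holes, $|X|$ and $|Y|$ are bounded by a power of $1/d$.
So there is $K=K(n)$ such that \eqref{lift} holds there with constants
$O(d^{-K})$, provided $|\delta|d^{-K}$ is small.

Let $\tS$ be the universal cover of $S$, on which we fix a primitive $s$. Its
holes are the points added by completion. Let $\cG$ be the group of all lifts of
$\id$ and $\iota$. For $g\in\cG$ write $s\circ g=\pm s+\omega_g$. Since
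$S/\iota=\C$ is simply connected, $\cG$ is generated by the \emph{reflections},
that is, the lifts of $\iota$ fixing a Weierstrass point. A \emph{saddle
connection} is a straight segment joining holes, with no hole inside. We identify
it with its displacement vector.

For a given $\delta$, the \emph{height} of a vector $\zeta\in\C$ is
\[
\hh\zeta=2\pi\IM(\zeta/\epsilon).
\]
Words such as horizontal, upper and left refer to the coordinate $s/\epsilon$. The
horizontal rays from a hole divide its neighborhood into upper and lower
half-discs, which we call \emph{petals}. At a hole $v$ we have
$((s-s(v))/\epsilon)^2\sim\kappa^{-2}x^{-\kappa}$. So along the vertical ray of a
petal, $\arg x$ tends to one of the $\kappa$ arguments for which $x^\kappa<0$. We
call it the \emph{label} of the petal. On $S$ each label belongs to exactly one
upper and one lower petal, and $\iota$ interchanges them. When $\arg\delta$
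varies, the petals turn continuously and keep their labels.

\begin{lemma}\label{flat}
{\rm(a)} The directions of saddle connections are dense. In each of them the
saddle connections cut $S$ into finitely many cylinders.

{\rm(b)} Each such cylinder is invariant under $\iota$, and its middle curve
contains two Weierstrass points.

{\rm(c)} Given an ordered pair of labels, there exist a value of $\arg\delta$, an
upper petal at a hole $v$ of $\tS$ with the first label, a lower petal at a hole
$w$ with the second label, and a deck transformation $g$ with $\omega_g\neq0$,
with the following property. For all large $N$ a saddle connection rises from the
first petal to the image of the second under $g^N$.
\end{lemma}

\begin{proof}
By the Schwarz--Christoffel formula, $s$ maps the $X$-plane, slit along the rays
$X^{n+1}\le-1$, onto a regular $(n+1)$-gon $\Pi$. The surface $S$ is made of $\Pi$
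and $-\Pi$, with parallel sides glued and vertices removed. For $n\ge4$, (a) is a
theorem of W.~A.~Veech \cite{Ve}. For $n=2,3$ the surface is a torus with holes at
torsion points, and (a) is elementary.

A cylinder not invariant under $\iota$ would embed in the $X$-plane. One of its
halves would then lie inside the Jordan curve formed by the middle curve. But both
halves accumulate at holes, so both are unbounded. Thus $\iota$ acts on the
cylinder by $s\mapsto{\rm const}-s$, which gives (b).

Let $v_0,\dots,v_n$ be the vertices of $\Pi$ in order, and let $1\le r\le\kappa$.
The corner at a vertex corresponds to a sector of angle $2\pi/(n+1)$ at
$X=\infty$, and the chords from the vertex divide it into $\kappa$ equal parts.
So the limits of $\arg X$ at the two ends of the chord $v_0v_r$ differ by
\[
\frac{2\pi(r-1)}{n+1}\Bigl(1+\frac2\kappa\Bigr)=\frac{2\pi(r-1)}\kappa .
\]
The values of $\arg\delta$ which make the chord vertical are spaced by
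$\pi/\kappa$. For each of them either the chord or its image under $\iota$ rises
from the end $v_0$. Since $\arg x=2\arg\delta+\arg X$, every ordered pair of labels
is realized by a vertical saddle connection of this kind.

The trapezoid $v_0v_1v_rv_{r+1}$ (a triangle if $r=1$) and its image under
$\iota$ form a cylinder, which this saddle connection crosses. Lift the cylinder
to $\tS$, let $v,w$ be the ends of a lifted saddle connection, and let $g$
generate the translations of the lifted cylinder. The segments from $v$ to $g^Nw$
are saddle connections, and their directions tend to that of the cylinder. Turn
$\arg\delta$ along with them until the cylinder is vertical. The labels do not
change, and (c) follows.
\end{proof}

A lift of one of these cylinders to $\tS$ will be called a \emph{strip}.

\subsection*{Formal charts}
A \emph{formal chart} is a pair $\hat F=(\hat T,\hat\Delta)$ of formal Laurent
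series in $\delta$, with coefficients holomorphic on $\tS$, such that
\[
\hat F\circ\sigma=\hat F+(1,0),\qquad \hat\Delta=\delta(1+O(\delta)),\qquad
\hat\Delta^\kappa\hat T=s+O(\delta).
\]
By \eqref{lift}, the first equation prescribes the $s$-derivative of each
coefficient in terms of the preceding ones. So formal charts exist, and they are
determined by their value at one point of $\tS$. This value is arbitrary apart
from the leading terms. Any two formal charts therefore differ by a formal
\emph{frame change}
\[
Z(T,\Delta)=(T+a(\Delta),b(\Delta)),\qquad a=o(\Delta^{-\kappa}),\quad b\sim\Delta .
\]
Suppose that a reflection $g$ fixes $q$, and that $\hat T=t(\hat\Delta)$ at $q$.
Then $(2t(\hat\Delta)-\hat T,\hat\Delta)\circ g$ is a formal chart equal to $\hat
F$ at $q$, hence everywhere. Consequently, for all $g\in\cG$,
\begin{equation}\label{periods}
\hat F\circ g=\bigl(\pm\hat T+\hat\Omega_g(\hat\Delta),\hat\Delta\bigr),\qquad
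\hat\Omega_g(\Delta)=\Delta^{-\kappa}(\omega_g+O(\Delta)).
\end{equation}

Let $q_0,q_1$ be consecutive Weierstrass points on the middle line of a strip $C$.
There is a unique formal chart $\hat F_C$ with
\begin{equation}\label{norm}
\hat\Delta^\kappa\hat T=s\quad\text{at } q_0\text{ and at }q_1 .
\end{equation}
Indeed, if some formal chart has $\hat T=t_i(\hat\Delta)$ at $q_i$, the required
frame change is given by
\begin{equation}\label{ab}
b^\kappa(t_1-t_0)=s(q_1)-s(q_0),\qquad a=s(q_0)b^{-\kappa}-t_0 .
\end{equation}
The map $\Phi$ lifts to a formal map $(s+O(\delta),\delta(1+O(\delta)))$ which
commutes with $\cG$. In particular it preserves the curves $s=s(q_i)$. Hence
\begin{equation}\label{same}
\hat F'_C\circ\Phi=\hat F_C\qquad\text{for every strip }C.
\end{equation}
Fix one strip $C_0$, put $\hat F=\hat F_{C_0}$, and write $\hat F_C=\hat Z_C\hat
F$. By \eqref{same}, \emph{the series $\hat Z_C$ and $\hat\Omega_g$ are the same
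for $\sigma$ and for $\sigma'$.}

We shall also use a \emph{shift by $c$}, which means subtracting $(c,0)$ from all
the primed charts. Since $\hat F\circ\sigma^c=\hat F+(c,0)$, it replaces $\Phi$ by
$\Phi\sigma^c$ in \eqref{same}. It changes neither $\hat Z_C$ nor, for deck
transformations $g$, the series $\hat\Omega_g$.

\section{Sectorial linearizations}

From now on, functions are holomorphic for $p$ in an open subset of $\tS$, for
$\arg\delta$ in an open arc, and for $|\delta|$ small. How small may depend on a
compact set of $(p,\arg\delta)$, and estimates are uniform on such compact sets.
We write $f=O^*(e^{-\phi})$ if $|f|\le e^{-\phi+o(1/|\epsilon|)}$, and
\[
f\equiv_\zeta g\quad\text{if}\quad f-g=O^*(e^{-|\hh\zeta|}).
\]
We call $f$ \emph{exponentially small} if $f=O(e^{-\eta/|\epsilon|})$ for some
$\eta>0$. These estimates are preserved by differentiation.

We use two standard facts, both valid with holomorphic parameters \cite{L}.
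Suppose that functions $f_i$ on consecutive sectors have exponentially small
differences. By the \emph{Cauchy--Heine formula}, $f_i=f+h_i$, where $f$ is
holomorphic on the union and the $h_i$ are bounded, with a common asymptotic power
series. If the sectors cover a punctured disc and the $f_i$ are bounded, then by
the \emph{Ramis--Sibuya theorem} they have a common asymptotic power series, and
they are exponentially small if this series is zero.

A \emph{chart} is a holomorphic map $F=(T,\Delta)$ with
\[
F\circ\sigma=F+(1,0),\qquad \Delta=\delta(1+o(1)),\qquad \Delta^\kappa T=s+o(1).
\]
It is invertible, and $2\pi\IM T=\hh s+o(1/|\epsilon|)$. By \eqref{lift}, orbits
follow horizontal segments with an error $O(\delta)$. So the functional equation
\emph{extends a chart horizontally}, as long as no hole is met.

Let $F_1,F_2$ be charts on a convex set $U\subset\tS$. Then $F_2F_1^{-1}$ commutes
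with $T\mapsto T+1$, so
\begin{equation}\label{modes}
F_2F_1^{-1}=\id+\sum_{l\in\mathbb Z}e^{2\pi ilT}R_l(\Delta).
\end{equation}
The term with index $l$ is the \emph{mode of order $l$}, and $\id+R_0$ is a frame
change. The whole sum is $O^*(1)$ throughout the band of heights of $U$. By
Cauchy's inequalities, the positive modes add up to $O^*(e^{-d_-})$ and the
negative modes to $O^*(e^{-d_+})$. Here $d_-$ is the height of the point above the
bottom of $U$, and $d_+$ is its depth below the top.

\begin{lemma}\label{cyl}
Each strip $C$ carries a chart $F_C$, defined whenever $C$ is not horizontal, such
that
\begin{equation}\label{equiv}
F_{gC}\circ g=(\pm T+\omega_g\Delta^{-\kappa},\Delta)\circ F_C,\qquad g\in\cG .
\end{equation}
Let $\omega$ be the period of $C$ and $0<\beta<1/4$. On a fixed neighborhood of
the middle line, $F_C$ and its inverse are holomorphic in the region
\[
\cD_\beta=\{\,|\IM(\epsilon/\omega)|>|\epsilon/\omega|\,|\delta|^\beta,\
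|\delta|\text{ small}\,\},
\]
and there $\Delta^\kappa T-s$ and $\Delta/\delta-1$ are $O(|\delta|^{1/2})$.
\end{lemma}

\begin{proof}
Place $s=0$ at $q_0$. Take $\Delta\in\cD_\beta$ as a parameter, and put
$\varepsilon=\Delta^\kappa$ and $\delta=\Delta e^r$. In the coordinates
$\xi=(s,r)$ write $\sigma$ in the form \eqref{mid}, with $\varepsilon G$ in place
of $G$. Then
\[
G=(1+\kappa r+g_1,\ g_2),\qquad g_1=e^{\kappa r}-1-\kappa r+O(\Delta),\quad
g_2=O(\Delta).
\]
These functions are $\omega$-periodic in $s$. By reversibility $g_1$ is even and
$g_2$ is odd in $s$.

We look for $m(s)=(s+u(s),r(s))$, with $u$ odd, $r$ even, both $\omega$-periodic,
such that
\[
m(s+\varepsilon)-m(s)=\tfrac\varepsilon2\bigl(G(m(s+\varepsilon))+G(m(s))\bigr).
\]
Let $\mathcal K$ annihilate constants and multiply $e^{2\pi i\nu s/\omega}$ by
$\frac\varepsilon2\coth(\pi i\nu\varepsilon/\omega)$ for $\nu\ne0$. It reverses
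parity. Work in the Banach algebra of Fourier series converging absolutely on a
closed substrip. There $\|\mathcal K\|=O(|\Delta|^{-\beta})$, because
$|\coth z|\le1+1/|\RE z|$. The function $g_2\circ m$ is odd and so has mean zero.
Thus it suffices to find a fixed point of $(u,r)\mapsto(u^*,r^*)$, where
\[
r^*=\mathcal K(g_2\circ m)-\kappa^{-1}\operatorname{mean}(g_1\circ m),\qquad
u^*=\mathcal K(\kappa r^*+g_1\circ m).
\]
On the ball $\|u\|,\|r\|\le|\Delta|^{1/2}$ this map has size
$O(|\Delta|^{1-2\beta})$ and Lipschitz constant $O(|\Delta|^{1/2-2\beta})$. So it
has a unique fixed point, holomorphic in $\Delta$.

Put $\Psi(s)=(m-\frac\varepsilon2G\circ m)(s+\varepsilon/2)$. Then
$\sigma\Psi(s)=\Psi(s+\varepsilon)$, and $\Psi$ commutes with $s\mapsto-s$ and
$s\mapsto s+\omega$. Doing this with a slightly larger $\beta$, we can invert
$(s,\Delta)\mapsto\Psi$ over $\cD_\beta$ by Cauchy's inequalities. Restoring the
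origin of $s$, let $F_C$ be the inverse followed by
$(s,\Delta)\mapsto(s/\Delta^\kappa,\Delta)$, extended horizontally. Uniqueness of
the fixed point gives \eqref{equiv}.
\end{proof}

By \eqref{equiv}, $F_C$ satisfies \eqref{norm}. It also follows that \emph{every
relatively compact convex set $U\subset\tS$ carries a chart near every value of
$\arg\delta$.} Indeed, a slightly larger convex set contains a segment spanning
all the heights of $\overline U$. By Lemma~\ref{flat}(a) we can move the segment
slightly so that it lies in a non-horizontal strip $C$. Then extend $F_C$
horizontally from a neighborhood of the segment.

\begin{lemma}\label{watson}
Let $I$ be a maximal arc on which $\hh\zeta>0$. Let $f_i=O^*(1)$ be functions on
sectors covering $I$, with $f_i\equiv_\zeta f_k$ on the overlaps. If
$f_i\equiv_\zeta0$ near both ends of $I$, then $f_i\equiv_\zeta0$ on all of $I$.
\end{lemma}

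\begin{proof}
For $0<t<1$ put $g_i=f_ie^{-2\pi it\zeta/\epsilon}$, so that
$|g_i|=|f_i|e^{t\hh\zeta}$. The $g_i$ have exponentially small differences. On a
large closed subarc, therefore, $g_i=g+O(1)$ with $g$ holomorphic. The function
$g$ is of exponential type in $1/\epsilon$ and bounded on the two boundary rays.
The opening in $\epsilon$ is less than $\pi$, so $g$ is bounded by the
Phragm\'en--Lindel\"of principle. Let $t\to1$.
\end{proof}

A formal Laurent series $\hat f$ is \emph{summable along $\zeta$} if there are
functions $f_i$ on sectors covering a punctured disc, asymptotic to $\hat f$, with
$f_i\equiv_{\zeta'}f_k$ for all $\zeta'$ near $\zeta$. The family $(f_i)$ is
called a \emph{sum} and denoted by $f^\zeta$. It is also a sum along all vectors
near $\zeta$.

The difference of two sums is exponentially small by the Ramis--Sibuya theorem,
and hence $\equiv_\zeta0$ by Lemma~\ref{watson}. So the sum is unique modulo
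$\equiv_\zeta$. Summability is preserved by algebraic operations, by
differentiation, and by composition and inversion of charts and frame changes.
By uniqueness, formal identities hold for the sums modulo $\equiv_\zeta$.

Let $S_\zeta$ be the set of $p\in\tS$ such that the segment $p+[-\zeta,\zeta]$
meets no hole. It is the complement of the \emph{slits} of length $|\zeta|$ which
leave the holes in the directions $\pm\zeta$. Call $\zeta\ne0$ \emph{generic} if
no saddle connection parallel to $\zeta$ has length at most $2|\zeta|$. Generic
vectors form an open dense set containing all short vectors.

For generic $\zeta$ the slits in $S$ are disjoint arcs attached to the punctures,
so $S_\zeta$ is connected. It contains the Weierstrass points, since such a point
on a slit would be the midpoint of a saddle connection of length at most
$2|\zeta|$.

\begin{prop}\label{sum}
{\rm(a)} If a formal chart is summable along $\zeta$ at one point of a component
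of $S_\zeta$, then it is so at every point $p$ of that component. Near $p$ the sum
$F^\zeta$ can be taken to consist of charts defined near $p+[-\zeta,\zeta]$.

{\rm(b)} Let $\Gamma$ be a connected open subset of that component, and let $F$ be
a chart near $\Gamma+[-\zeta,\zeta]$, for some arc of $\arg\delta$. If
$F\equiv_\zeta F^\zeta$ at one point of $\Gamma$, then this holds on all of
$\Gamma$.

{\rm(c)} If $\zeta$ is generic, then each $\hat F_C$ is summable along $\zeta$ on
$S_\zeta$. Hence so are $\hat Z_C$ and $\hat\Omega_g$.

{\rm(d)} If $\zeta$ is parallel to $C$, then $\hat F_C$ is summable along $\zeta$
on $C$, and $F_C\equiv_\zeta F_C^\zeta$.
\end{prop}

\begin{proof}
Let $U$ be a convex neighborhood of $p+[-\zeta,\zeta]$. Consider points $p'$ near
$p$ and vectors $\zeta'$ near $\zeta$. By the estimates for \eqref{modes}, two
charts on $U$ differ at $p'$ by a frame change independent of $p'$, modulo
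$\equiv_{\zeta'}$. So if they agree modulo $\equiv_{\zeta'}$ at one such point,
they agree at all of them.

Suppose that the formal chart has a sum $(f_i)$ at one such point $p'$. Refine the
sectors, take charts $F_i$ on $U$, and change their frames so that $F_i=f_i$ at
$p'$. Then $F_i\equiv_{\zeta'}F_k$ on a neighborhood of $p$ independent of $p'$.
The $F_i$ therefore have a common expansion. It is a formal chart which equals the
given one at $p'$, hence everywhere. So summability is an open and closed
condition, which proves (a). The first paragraph now gives (b).

The formal chart with the value $(s(q_0)/\epsilon,\delta)$ at $q_0$ is trivially
summable there. In both (c) and (d), the points $q_0$ and $q_1$ lie in one
component of $S_\zeta$. So (a) and \eqref{ab} show that $\hat F_C$ is summable on
this component. In (d), choose a frame change $Z$ with $ZF_C=F_C^\zeta$ at $q_0$.
By (b), $ZF_C\equiv_\zeta F_C^\zeta$ on $C$. Both $F_C$ and $F_C^\zeta$ satisfy
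\eqref{norm} modulo $\equiv_\zeta$, so \eqref{ab} gives $Z\equiv_\zeta\id$.
\end{proof}

\section{Stokes maps and saddle connections}

In this section $F^\zeta$ is the sum of the fixed formal chart $\hat F$. The
primed charts may have been shifted.

Fix an upper petal at a hole $v$ of $\tS$, and a generic $\zeta$ with
$\hh\zeta>0$. The petal contains the beginning of one slit $v+(0,\zeta]$. Take
points $p^-$ and $p^+$ close to $v$ on the left and right horizontal rays bounding
the petal. Let $F^\pm$ be charts near $p^\pm+[-2\zeta,2\zeta]$ with
$F^\pm\equiv_\zeta F^\zeta$ at $p^\pm$. Extend both horizontally across
$v+(0,2\zeta]$.

By Proposition~\ref{sum}(b), $F^\pm$ represents $F^\zeta$ on its own side of the
slit, and both represent it just beyond the tip. So the modes of order $l\le0$ in
$F^+(F^-)^{-1}-\id$ add up to a term $\equiv_\zeta0$ at the height of the tip, and
therefore also below it. Along the slit we obtain
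\begin{gather}
F^+\equiv_\zeta J^\zeta\circ F^-,\qquad J^\zeta=\id+\sum_{l\ge1}J_l^\zeta,
\label{jump}\\
J^\zeta_l=e^{2\pi il(T-s(v)/\Delta^\kappa)}\bigl(a_l(\Delta),b_l(\Delta)\bigr),
\qquad a_l,b_l=O^*(1).\notag
\end{gather}
The last bound holds because the transition map is defined at arbitrarily small
heights above $v$. We call $J^\zeta$ the \emph{Stokes map} of the petal, and
$(a_l,b_l)$ the \emph{coefficient} of $J_l^\zeta$. The Stokes map is defined at
all heights above $v$. When modes are said to be equal modulo an error, we refer
to their coefficients.

The charts $F^\pm$ are determined modulo $\equiv_\zeta$ near $p^\pm$, and hence at
small heights above $v$. So $J^\zeta$ and each of its coefficients are determined
modulo $\equiv_\zeta$. Moreover, $F^\pm$ can be chosen to serve for all vectors
near $\zeta$. Consequently:
\begin{equation}\label{path}
\parbox{0.85\textwidth}{$J^\zeta$ and its coefficients are constant modulo
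$\equiv_{\zeta_0}$ along any path of generic vectors $\zeta$ with
$\hh\zeta\ge\hh{\zeta_0}>0$.}
\end{equation}
Short vectors are generic. So modulo exponentially small terms $J_l^\zeta$ is
independent of $\zeta$. We denote its class by $V_l$. By following the petal,
$V_l$ is defined for all real values of $\arg\delta$. Identities between such
classes are always understood modulo exponentially small coefficients.

A lower petal gives in the same way a jump from left to right, with modes
$V_{-l}$, $l\ge1$. The next two lemmas hold for lower petals too. We say that the
Stokes data \emph{agree below order $k$} if $V_{\pm l}=V'_{\pm l}$ for all $l<k$,
all petals and all $\arg\delta$. They \emph{vanish below order $k$} if in addition
these modes are zero.

\begin{lemma}\label{exact}
If $V_l=V_l'$ at a petal for all $\arg\delta$, then
$J_l^\zeta\equiv_\zeta J_l^{\prime\zeta}$ for every generic $\zeta$. Likewise, if
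$V_l=0$, then $J_l^\zeta\equiv_\zeta0$.
\end{lemma}

\begin{proof}
Let $f^\zeta$ be the coefficient of the difference, or of $J_l^\zeta$ in the
second case. It is defined modulo $\equiv_\zeta$ on an arc where $\hh\zeta>0$. At
an end of the arc choose $\zeta'$ close to $\zeta$ with $\hh{\zeta'}>0$. Near this
end $f^\zeta\equiv_\zeta f^{\zeta'}$ by \eqref{path}. Also $f^{\zeta'}$ is
exponentially small there, with a uniform rate, while $|\epsilon|\hh\zeta\to0$. So
$f^\zeta\equiv_\zeta0$ near both ends, and Lemma~\ref{watson} applies.
\end{proof}

By \eqref{periods}, moving a petal by $g\in\cG$ conjugates its Stokes map by
$(\pm T+\Omega_g(\Delta),\Delta)$, where $\Omega_g$ is a sum of $\hat\Omega_g$. If
$g$ is a lift of $\iota$, it also inverts the Stokes map. The mode of order $k$ of
the conjugate is the push-forward of $V_k$, viewed as a vector field
$(\cdot)\partial_T+(\cdot)\partial_\Delta$, plus terms involving only lower modes.

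Call $W$ a \emph{leading mode} in either of two cases: the data agree below order
$k$ and $W=V_k-V'_k$; or they vanish below order $k$ and $W$ is a linear
combination of $V_k$ and $V_k'$. A leading mode transforms as a vector field under
deck transformations.

Call a function $f$ on a sector \emph{large} if $r^\kappa\log|f(r\Delta)|\to0$ in
$L^1_{\rm loc}$ as $r\to0$. A product of large functions is large, and a large
function is not exponentially small on any subsector.

\begin{lemma}\label{large}
Let $(a,b)$ be the coefficient of a leading mode at a petal. Then $b$ is either
exponentially small for all $\arg\delta$, or large for all $\arg\delta$. In the
first case the same alternative holds for $a$.
\end{lemma}

\begin{proof}
Let $f=b$, or $f=a$ if $b$ is exponentially small. When $\arg\delta$ increases by
$2\pi$, the petal goes to its image under a deck transformation $g$ which fixes
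the hole, so that $\omega_g=0$. Hence $f$ is multiplied by $e^\nu$, where
$\nu=O(\Delta^{1-\kappa})$ is a constant multiple of $\Omega_g$. The factor
$\exp(-\nu\log\Delta/2\pi i)$ and its inverse are $O^*(1)$. Multiplying by it, we
may assume that $f$ consists of functions $f_i=O^*(1)$ on sectors covering a
punctured disc, with exponentially small differences.

By the Cauchy--Heine formula, $f_i=f_*+h_i$, with $f_*$ holomorphic on the
punctured disc and $h_i$ having an asymptotic power series. If $f_*$ is not
essentially singular, the $f_i$ have a Laurent expansion. If that is zero, they
are exponentially small. In all other cases there is $N$ such that, for all small
$r$, $\max_{|\Delta|=r}|f|\ge r^N$.

In these cases consider the subharmonic functions $r^\kappa\log|f_i(r\Delta)|$.
Any sequence $r\to0$ has a subsequence along which they tend to $-\infty$, or in
$L^1_{\rm loc}$ to subharmonic functions $u_i\le0$. By Hartogs' lemma and the
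lower bound, some $u_i$ attains the value $0$, so it vanishes identically. Since
the differences are exponentially small, the neighboring limits vanish on the
overlaps, and hence identically. Thus all $u_i$ vanish, and $f$ is large.
\end{proof}

Now let $\gamma$ be a saddle connection of $\tS$, rising from an upper petal at
$v$ to a lower petal at $w$. Let $C^-$ and $C^+$ be the strips parallel to
$\gamma$ on its left and right. Extending their charts horizontally across
$\gamma$, put
\[
\Theta=F_{C^+}\circ F_{C^-}^{-1}.
\]
We factor $\Theta$ in two ways. Fix $L>2$ and write $\equiv$ for
$\equiv_{(L-1)\gamma}$. Take generic vectors $\zeta_1,\zeta_2$ very close to
$L\gamma$, leaning to the left and to the right of $\gamma$ respectively. Let
$Z_i^\pm$ be the sum of $\hat Z_{C^\pm}$ along $\zeta_i$. By
Proposition~\ref{sum}(d), $F_{C^\pm}\equiv Z_i^\pm F^{\zeta_i}$ near the middle
line of $C^\pm$.

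Travel horizontally from the middle line of $C^-$ to that of $C^+$, through an
interior point $p$ of $\gamma$. If $\zeta_1$ is close enough to $L\gamma$, the
slits of $S_{\zeta_1}$ met on the way are the following. In $C^-$ we cross slits
rising from the boundary of $C^-$: one from the given petal at $v$, and the others
from holes strictly below $v$. In $C^+$ we cross slits descending from the
boundary of $C^+$: one from the given petal at $w$, and the others from holes
strictly above $w$. For $\zeta_2$ the descending slits come first and the rising
ones last. Between slits the sum is its own horizontal extension, by
Proposition~\ref{sum}(b). So \eqref{jump} gives, at the height of $p$,
\begin{equation}\label{fact}
\Theta\equiv Z_1^+B_1A_1(Z_1^-)^{-1}\equiv Z_2^+A_2B_2(Z_2^-)^{-1}.
\end{equation}
Here $A_i$ is the composition of the Stokes maps of the rising slits, and $B_i$
that of the descending slits. Only finitely many slits can occur as $p$ varies.
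The same formulas hold for $\Theta'$, \emph{with the same maps $Z_i^\pm$}.

\begin{prop}\label{wall}
Suppose that the Stokes data vanish below order $j$ and agree below order
$k\ge j$. Take the positive modes at $v$ and the negative modes at $w$. Then their
Lie brackets satisfy
\[
[V_k,V_{-j}]=[V'_k,V'_{-j}],\qquad [V_j,V_{-k}]=[V'_j,V'_{-k}].
\]
As before, this means that after the product of the two exponential factors is
removed, the difference is exponentially small.
\end{prop}

\begin{proof}
Take $L=k+3$, and let $p$ lie in the lower half of $\gamma$. Put
$Y^\pm=(Z_2^\pm)^{-1}Z_1^\pm$, so that
\begin{equation}\label{two}
Y^+B_1A_1\equiv A_2B_2Y^-.
\end{equation}
Let $A$ be the Stokes map $J^{\zeta_1}$ at $v$, and put $\varrho=e^{-\hh{w-p}}$.
There is $\eta>0$, independent of $p$, such that with $E=e^{-\eta/|\epsilon|}$ we
have $\varrho\le E$ and
\[
Y^\pm=\id+O^*(E),\quad A_i=A+O^*(E),\quad B_i=\id+V_{-j}+O^*(\varrho^jE).
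\]
The first estimate holds because both sums are also sums along a common short
vector. The other two follow from \eqref{path} and the fact that the remaining
holes are strictly below $v$ or strictly above $w$. In the last one we also use
Lemma~\ref{exact} to discard the modes of order $-l$ with $l<j$.

Since $V_{-j}=O^*(\varrho^j)$, expanding \eqref{two} to first order in $B_i-\id$
gives
\begin{equation}\label{lin}
DA\cdot V_{-j}-V_{-j}\circ A=Y^+A_1-A_2Y^-+O^*(\varrho^jE).
\end{equation}
Subtract the same identity for $\sigma'$, and take the mode of order $k-j$.

The modes of order less than $k$ in $Y^+A_1$ and $A_2Y^-$ depend only on $Y^\pm$
and on the modes of order less than $k$ of the Stokes maps. By Lemma~\ref{exact}
they are the same for $\sigma$ and $\sigma'$ modulo $\equiv$. So the right side
contributes $O^*(\varrho^jE)$.

On the left side of \eqref{lin}, the mode of order $k-j$ is
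$DV_k\cdot V_{-j}-DV_{-j}\cdot V_k$ plus terms built from $V_{-j}$ and the modes
$V_l$ with $1\le l<k$. If $k=j$, these terms are zero. If $k>j$, they are the same
for $\sigma$ and $\sigma'$. In both cases, after decreasing $\eta$ independently
of $p$,
\[
[V_k,V_{-j}]-[V'_k,V'_{-j}]=O^*(\varrho^jE).
\]
The product of the two exponential factors has size $\varrho^je^{-k\hh{p-v}}$.
Taking $p$ close to $v$, we get the first identity. The second is proved in the
same way with $p$ close to $w$.
\end{proof}

\section{Proof of Theorem~\ref{t2}}

We first choose the shift so that all Stokes data agree. We then show that the
charts of the strips give a single holomorphic conjugacy.

\begin{lemma}\label{agree}
After a shift by a suitable rational number, $V_l=V_l'$ for all $l\ne0$ and all
petals.
\end{lemma}

\begin{proof}
We may assume that the data vanish below some order $j$, but not below order
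$j+1$. Take two labels, and let $v,w,g$ be as in Lemma~\ref{flat}(c). Consider
leading modes
\[
W=e^{\lambda T}(a\,\partial_T+b\,\partial_\Delta)\ \text{ at }v,\qquad
U=e^{-\mu T}(a_*\partial_T+b_*\partial_\Delta)\ \text{ at }w,
\]
where $\lambda,\mu$ are positive multiples of $2\pi i$. The factors
$e^{-\lambda s(v)/\Delta^\kappa}$ and $e^{\mu s(w)/\Delta^\kappa}$ have been
absorbed into $a,b,a_*,b_*$. The words zero and large refer to these functions
with the factors removed.

Put $\Omega=\Omega_g$, and denote $d/d\Delta$ by a dot. The mode corresponding to
$U$ at $g^Nw$ is
\[
U_N=e^{-\mu(T-N\Omega)}\bigl((a_*+N\dot\Omega b_*)\partial_T+b_*\partial_\Delta\bigr).
\]
A direct computation gives
$[W,U_N]=e^{(\lambda-\mu)T+\mu N\Omega}(P\partial_T+Q\partial_\Delta)$, with
\begin{align*}
P&=\bigl(\mu N\dot\Omega b-(\lambda+\mu)a\bigr)(a_*+N\dot\Omega b_*)
 +b\,(a_*+N\dot\Omega b_*)^{\displaystyle\cdot}-b_*\dot a,\\
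Q&=(\mu-\lambda)N\dot\Omega bb_*-\mu ab_*-\lambda ba_*+b\dot b_*-b_*\dot b .
\end{align*}
These are polynomials in $N$. The identities of Proposition~\ref{wall} hold for
all large $N$, so they hold for each power of $N$ separately. The coefficient of
$N^2$ in $P$ is $\mu\dot\Omega^2bb_*$, and
$\dot\Omega\sim-\kappa\omega_g\Delta^{-\kappa-1}$. By Lemma~\ref{large}, a product
such as $bb_*$ is zero only if one factor is zero for all $\arg\delta$. This also
applies to $a$ when $b=0$, and to $a_*$ when $b_*=0$.

\emph{Order $j$.} Start with the unshifted charts. Put $W^\pm=V_j\pm V_j'$ and
$U^\pm=V_{-j}\pm V'_{-j}$, so that $\lambda=\mu$. Proposition~\ref{wall} says
\[
[W^+,U^-_N]+[W^-,U^+_N]=0 .
\]
The coefficient of $N^2$ gives, for any two labels,
\begin{equation}\label{bb}
b^+b_*^-+b^-b_*^+=0 .
\end{equation}
If the labels are equal, the two petals are related by a lift of $\iota$. Then
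$b_*^\pm$ is obtained from $b^\pm$ by multiplying by one invertible factor, the
same for both signs. The same holds for $a^\pm$ when $b^\pm=0$. Thus \eqref{bb}
gives $b^+b^-=0$ at every label. If $b^+\ne0$ at some label, then $b^-=0$ there,
and \eqref{bb} gives $b^-_*=0$ at all labels. So one of $b^+,b^-$ vanishes at all
petals. We claim that one of $W^+,W^-$ does too. The relations are symmetric in
the two signs, so assume that $b^-$ and $b_*^-$ vanish.

The component $Q$ and the coefficient of $N$ in $P$ now give
\[
a^-b_*^++b^+a_*^-=0,\qquad -2a^-b_*^++b^+a_*^-=0 .
\]
Hence $a^-b_*^+=0$ for any two labels. If $b_*^+\ne0$ at some label, then $W^-=0$
at all labels. Otherwise $b^+$ also vanishes everywhere, and $P$ gives
$a^+a_*^-+a^-a_*^+=0$. The argument used for \eqref{bb} then shows that $a^+$ or
$a^-$ vanishes at all labels. This proves the claim.

So either $V'_{\pm j}=V_{\pm j}$ at all petals, or $V'_{\pm j}=-V_{\pm j}$ at all
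petals. A shift by $c$ multiplies $V_l'$ by $e^{2\pi ilc}$. In the second case we
shift by $1/(2j)$. Now the data agree below order $j+1$. Also $V_j$ is non-zero at
some upper petal, and $V_{-j}$ at some lower petal.

\emph{Higher orders.} We observe that $[W,U_N]$ cannot vanish for all large $N$
when $W$ and $U$ are both non-zero. Otherwise the coefficient of $N^2$ gives
$bb_*=0$. If $b=0$, then $a$ is large and $Q=-\mu ab_*$ forces $b_*=0$. If
$b_*=0$, then $a_*$ is large and $Q=-\lambda ba_*$ forces $b=0$. So $b=b_*=0$, and
$P=-(\lambda+\mu)aa_*$ is large, a contradiction.

Suppose that the data agree below order $k>j$. Apply this observation and
Proposition~\ref{wall} with $W=V_k-V_k'$ at any label, and $U=V_{-j}$ at a label
where it is not zero. We get $V_k=V_k'$. Taking $W=V_j$ and $U=V_{-k}-V'_{-k}$, we
get $V_{-k}=V'_{-k}$. The lemma follows by induction.
\end{proof}

Fix the shift $c$ given by Lemma~\ref{agree}.

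\begin{lemma}\label{theta}
$\Theta=\Theta'$ for every saddle connection $\gamma$.
\end{lemma}

\begin{proof}
Use \eqref{fact} at the midpoint $p$ of $\gamma$. There the modes of order
$|l|>2L$ in the Stokes maps add up to a term $\equiv0$. The finitely many others
are the same for $\sigma$ and $\sigma'$ modulo $\equiv$, by Lemma~\ref{exact}. So
for $|t|<1$ the function
\[
f(\Delta)=(\Theta-\Theta')\bigl(s(p)/\Delta^\kappa+t,\ \Delta\bigr)
\]
is $O^*(e^{-(L-1)\hh\gamma})$ for every $L$.

We claim that for small $\beta$, $f$ is holomorphic and of polynomial growth on
the whole component of $\cD_\beta$ in which $\gamma$ is rising. For $\Delta$ in
this component, take the horizontal segment through $p$ joining the middle lines
of $C^-$ and $C^+$. Its length is $O(|\Delta|^{-\beta})$, and its distance from
the holes is at least a constant times $|\Delta|^\beta$. By Lemma~\ref{cyl} and
\eqref{lift}, the orbit which starts at the corresponding point near the middle
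line of $C^-$ follows this segment. The errors in $s$ and in $\log\delta$ are
$O(|\Delta|^{1/2-(K+2)\beta})$, which is $o(|\Delta|^\beta)$ if $\beta$ is small.
So the orbit arrives near the middle line of $C^+$ with $\delta\in\cD_{2\beta}$,
where $F_{C^+}$ is defined. Thus
\[
\Theta(T,\Delta)=F_{C^+}\,\sigma^{m+m'}F_{C^-}^{-1}(T-m,\Delta)-(m',0)
\]
for suitable integers $m,m'$ of polynomial size. The value does not depend on
their choice. The same applies to $\Theta'$, and the claim follows.

In the variable $z=\gamma/\Delta^\kappa$ the component is given by
$\IM z>{\rm const}\,|z|^{1-\beta/\kappa}$, with $|z|$ large. For
$1-\beta/\kappa<a<1$ it contains the image of a half-plane $\RE u>R$ under
$z=i(u+u^a)$. On this half-plane $f$ has polynomial growth, and along the real
axis it decays faster than every exponential. By the Phragm\'en--Lindel\"of
principle, $f=0$.
\end{proof}

We can now finish the proof. Let $\theta$ be the direction of a saddle connection.
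By Lemma~\ref{theta}, the maps $F_C'^{-1}F_C$, for the strips $C$ of direction
$\theta$, glue to one conjugacy $\Phi_\theta$ of $\sigma$ with $\sigma'$. It is
defined on $\tS$ whenever $\theta$ is not horizontal. By \eqref{equiv} it commutes
with deck transformations. If $g$ is a reflection, \eqref{equiv} shows that
\[
R=g^{-1}\Phi_\theta^{-1}g\,\Phi_\theta
\]
is the translation $T\mapsto T+2c$ in the charts $F_C$. So $R^m=\sigma^{2cm}$ if
$m$ is a denominator of $c$.

Let $D$ be a strip of another direction $\theta'$, with period $\omega$. Suppose
that neither direction is horizontal. The map
$F_D'\Phi_\theta F_D^{-1}=(T^*,\Delta^*)$ commutes with $T\mapsto T+1$, so for
fixed $\Delta$ it extends to an entire function of $T$. It also commutes with
$(T,\Delta)\mapsto(T+\omega\Delta^{-\kappa},\Delta)$. Hence $\Delta^*$ is doubly
periodic in $T$, and so constant. Then $\partial T^*/\partial T$ is doubly
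periodic as well. It follows that $T^*=T+a(\Delta)$ and $\Delta^*=\Delta$.

Take for $g$ a reflection preserving $D$. In the chart $F_D$, the map $R$ is the
translation by $2(c+a)$. Since $R^m=\sigma^{2cm}$, we get $a=0$. Thus
$\Phi_\theta=\Phi_{\theta'}$ wherever both are defined.

Two distinct directions are never both horizontal. So we obtain one map, defined
on each compact subset of $S$ for all small $\delta\ne0$. It has the form
$(s+o(1),\delta(1+o(1)))$, so it extends holomorphically to $\delta=0$. By
Proposition~\ref{sum}(d), its Taylor series is the lift of $\Phi\sigma^c$.

Let $\varphi_k$ be the part of weight $k$ of a component of $\Phi\sigma^c$. We
have shown that $|\varphi_k(X,Y)|\le A^k$ on $S\cap\{|X|\le2\}$, for some $A$. By
homogeneity and the maximum principle in $y$, $|\varphi_k|\le(Ar)^k$ on
\[
\{\,|x|\le2r^2,\ |y^2-x^{n+1}|\le r^{2n+2}\,\}.
\]
This set is a neighborhood of $0$. Taking $r<1/A$, we see that $\Phi\sigma^c$
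converges. Theorem~\ref{t2} is proved.

\section{Proof of Theorem~\ref{t1}}

Let $\Lambda$ be the group of rational $c$ for which $\sigma^c$ converges. Let
$\Phi$ correspond to a formal equivalence of $M$ with $M'$. By Theorem~\ref{t2},
$\Psi=\Phi\sigma^c$ converges for some rational $c$. This proves (iii). Since
$\Psi^{-1}\tau_1'\Psi\tau_1=\sigma^{-2c}$, we have $c\in\frac12\Lambda$.

Suppose that two formal equivalences $\Phi_1,\Phi_2$, of $M$ with $M_1$ and $M_2$,
have $c_1-c_2\in\Lambda$. Then $\Phi_2\Phi_1^{-1}=\Psi_2\sigma^{c_1-c_2}\Psi_1^{-1}$
converges, so $M_1$ and $M_2$ are holomorphically equivalent. Every subgroup of
$\mathbb Q$ is locally cyclic, so $\frac12\Lambda/\Lambda$ has at most two
elements. This proves (i).

The involutions of $\overline M$ are those of $M$ with $\tau_1$ and $\tau_2$
interchanged. Put $\chi=\sigma^{-1/2}\tau_1$. We have $\tau_2=\sigma^{-1}\tau_1$,
and both $\tau_1$ and $\rho$ conjugate $\sigma^{1/2}$ to $\sigma^{-1/2}$. Hence
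\[
\chi^2=\id,\qquad \chi\tau_1\chi=\tau_2,\qquad \chi\rho=\rho\chi .
\]
So $\chi$ is a formal equivalence of $M$ with $\overline M$. If $\sigma^{1/2}$
diverges, the classes in $\frac12\Lambda/\Lambda$ are those of $0$ and $-1/2$.
Then $\Phi$ or $\Phi\chi$ converges. This proves (ii).

It remains to find $M$ not equivalent to $\overline M$. Suppose that $n=2$. The
diagonal linear part of a formal automorphism of the pair must preserve the vector
field \eqref{lead}, so it is the identity. By \eqref{same} the automorphism is the
identity. Hence $\chi$ is the only formal equivalence of $M$ with $\overline M$.
It therefore suffices to find $M$ with $n=2$ for which $\sigma^{1/2}$ diverges.

For real $\lambda$ put $\psi(t)=t-i/4+i\lambda/t$. For real $t$ near $\infty$, the
curve
\[
z=\psi(t)^{-2}=t^{-2}+\tfrac i2t^{-3}+\cdots
\]
is an ordinary cusp. It is the zero set of a real analytic function
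$H=(\IM z)^2-\frac14(\RE z)^3+\cdots$. Let $M_\lambda$ be the surface
$z_2=H(z_1,\overline z_1)$. It has a parabolic complex tangent at $0$. The fixed
curves $H_z=0$ and $H_{\overline z}=0$ meet with multiplicity equal to the Milnor
number of the cusp, so $n=2$.

Both involutions preserve the complexified curve $H=0$, which is parametrized by
complex $t$. On it they act by $\tau_2=\psi^{-1}(-\psi)$ and
$\tau_1=\overline\psi{}^{-1}(-\overline\psi)$. Therefore
\[
\sigma(t)=t-i+i\lambda\Bigl(\frac1t-\frac2{t-i/2}+\frac1{t-i}\Bigr)+O(\lambda^2).
\]
The restriction of $\sigma^{1/2}$ to this curve is a formal series
$t-i/2+\sum_{k\ge1}c_k(\lambda)t^{-k}$. The $c_k$ are polynomials of degree at
most $k$, since this property holds for $\psi$ and is preserved by composition,
inversion and formal iteration.

Suppose that $\sigma^{1/2}$ converges for every real $\lambda$. By Baire's theorem
there is an interval on which $|c_k|\le A^k$ for some $A$ and all $k$. By the
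Bernstein--Walsh inequality, such a bound also holds for complex $|\lambda|\le1$.
Then $r(t)=\sum\frac{dc_k}{d\lambda}(0)\,t^{-k}$ converges near $\infty$, and it
satisfies the linearized equation
\[
r(t)+r(t-i/2)=i\Bigl(\frac1t-\frac2{t-i/2}+\frac1{t-i}\Bigr).
\]
Multiply by $e^{2\pi t}$ and integrate over a large circle. The left side gives
$0$, because $e^{\pi i}=-1$. The right side gives $2\pi i\cdot4i$. This
contradiction shows that $\sigma^{1/2}$ diverges for some real $\lambda$, and
completes the proof of Theorem~\ref{t1}.

\begin{thebibliography}{99}

\bibitem{AG} P.~Ahern and X.~Gong, \emph{Real analytic manifolds in $\C^n$ with
parabolic complex tangents along a submanifold of codimension one}, Ann. Fac. Sci.
Toulouse Math. (6) 18 (2009), 1--64.

\bibitem{B} E.~Bishop, \emph{Differentiable manifolds in complex Euclidean space},
Duke Math. J. 32 (1965), 1--21.

\bibitem{CMS} C.~Carminati, S.~Marmi and D.~Sauzin, \emph{There is only one KAM
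curve}, Nonlinearity 27 (2014), 2035--2062.

\bibitem{DDP} E.~Delabaere, H.~Dillinger and F.~Pham, \emph{R\'esurgence de Voros
et p\'eriodes des courbes hyperelliptiques}, Ann. Inst. Fourier 43 (1993),
163--199.

\bibitem{GeS} V.~Gelfreich and D.~Sauzin, \emph{Borel summation and splitting of
separatrices for the H\'enon map}, Ann. Inst. Fourier 51 (2001), 513--567.

\bibitem{G} X.~Gong, \emph{Divergence of the normalization for real Lagrangian
surfaces near complex tangents}, Pacific J. Math. 176 (1996), 311--324.

\bibitem{GS} X.~Gong and L.~Stolovitch, \emph{A survey on normal forms of real
submanifolds with CR singularity}, arXiv:2605.13157.

\bibitem{HY} X.~Huang and W.~Yin, \emph{A Bishop surface with a vanishing Bishop
invariant}, Invent. Math. 176 (2009), 461--520.

\bibitem{KS} M.~Klime\v s and L.~Stolovitch, \emph{Reversible parabolic
diffeomorphisms of $(\C^2,0)$ and exceptional hyperbolic CR-singularities},
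arXiv:2204.09449.

\bibitem{L} M.~Loday-Richaud, \emph{Divergent series, summability and resurgence
II}, Lecture Notes in Math. 2154, Springer, 2016.

\bibitem{MR} B.~Malgrange and J.-P.~Ramis, \emph{Fonctions multisommables}, Ann.
Inst. Fourier 42 (1992), 353--368.

\bibitem{Mo} J.~Moser, \emph{Analytic surfaces in $\C^2$ and their local hull of
holomorphy}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 397--410.

\bibitem{MW} J.~K.~Moser and S.~M.~Webster, \emph{Normal forms for real surfaces
in $\C^2$ near complex tangents and hyperbolic surface transformations}, Acta
Math. 150 (1983), 255--296.

\bibitem{PM} R.~P\'erez-Marco, \emph{Total convergence or general divergence in
small divisors}, Comm. Math. Phys. 223 (2001), 451--464.

\bibitem{Ve} W.~A.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein
series and an application to triangular billiards}, Invent. Math. 97 (1989),
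553--583.

\bibitem{Vo} S.~M.~Voronin, \emph{The Darboux--Whitney theorem and related
questions}, in Nonlinear Stokes phenomena, Adv. Soviet Math. 14, Amer. Math. Soc.,
1993, 139--233.

\bibitem{W} S.~M.~Webster, \emph{Holomorphic symplectic normalization of a real
function}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 19 (1992), 69--86.

\end{thebibliography}
\end{document}
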